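\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
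\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Bias of Quartic Gauss Sums at Products of Two Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove unconditionally the analogue of Patterson's conjecture for quartic Gauss sums at products of two Gaussian primes, with a smooth cutoff. The main term is a multiple of $X^{3/4}\log X$, and its coefficient is given explicitly by a Fourier coefficient of the quartic theta function. The formula holds for all quartic and angular twists, and for a family of non-negative weights supported on integers with at most $r$ prime factors, for every $r\geq 2$. The case $r=1$, that of the primes, is not reached. The main step is a mean square estimate for Gauss sums at level of distribution $X^{1/2}$, with only a logarithmic loss.
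\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Gauss Sums at Primes and Patterson's Bias}

For a primary Gaussian integer $c$, consider the normalized quartic Gauss sum and the angular character
$$ \gamma(c):=\frac{1}{\sqrt{\N c}}\sum_{y \bmod c}\leg{y}{c}_4 e^{2\pi i\,\mathrm{Tr}(y/c)},\qquad \xi(c):=\frac{c}{|c|}. $$
Gauss sums of any fixed order $n\geq 3$ are equidistributed on the unit circle as the modulus runs over primes. This is due to Heath-Brown--Patterson \cite{HBP} for $n=3$ and to Patterson \cite{Pa87} in general. For $n=3$, Patterson \cite{Pa78} conjectured a bias of size $X^{5/6}$. It was established under GRH by Dunn--Radziwi\l\l{} \cite{DR}, and unconditionally in the recent preprint \cite{OAI}. For $n=4$, David--Dunn--Hamieh--Lin \cite[Conjecture 1.2]{DDHL} conjectured that for each primary class $\beta$ modulo $4$ there is $b_\beta\neq 0$ such that
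\begin{equation}
\sum_{\substack{c\equiv\beta\,(4)\\ \N c\leq X}}\gamma(c)\xi(c)^{-\ell}\Lambda(c)=O_{\epsilon,\ell}(X^{\frac12+\epsilon})+X^{\frac34}\cdot
\begin{cases} b_\beta & \text{if }\ell=0,\\ -\ov{b_\beta} & \text{if }\ell=1,\\ 0&\text{otherwise.}\end{cases}
\label{Conj}
\end{equation}
They bounded the smoothed sums by $X^{5/6+\epsilon}$. Twisted versions of these sums control the low lying zeros of quartic twists of elliptic curves \cite{DDFW}, and upper bounds over function fields are given in \cite{Ma}.

Over all moduli $c$, a term of size $X^{3/4}$ comes directly from the pole of Kubota's Eisenstein series. The problem is to show that it survives when the number of prime factors of $c$ is restricted. To our knowledge, no asymptotic formula of this kind has appeared over a number field for any order $n\geq4$, even under GRH. In this paper we prove one for $n=4$ and products of two primes. Two obstacles have to be dealt with.
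\begin{itemize}
\item The quadratic large sieve bounds a bilinear sum of $\gamma(ab)$ by $X^{3/4+\epsilon}$ at best, and by $X^{5/6+\epsilon}$ in the ranges produced by Vaughan's identity. We use no bilinear decomposition of this type. We rely instead on the identity
\begin{equation}
\mu(c)\gamma(c)=\xi(c)\ov{\gamma(c)},
\label{MuGamma}
\end{equation}
which follows from the classical evaluation of quartic Jacobi sums. It is used in \cite[Remark 1.3]{DDHL}, following an observation of Farland, to relate the cases $\ell=0,1$ of (\ref{Conj}). By (\ref{MuGamma}), the sequences $\gamma$ and $\mu\gamma$ have the same level of distribution, and level $X^{1/2}$ for both is exactly what our weights require.
\item At level $X^{1/2}$, the Lindel\"of hypothesis on average for Kubota's series only gives the error term $X^{3/4+\epsilon}$ (see \cite[\S 1.2]{DDHL}, and \cite{CFD} for related estimates). We can afford less than one power of $\log X$. We adapt the inductive method of X.~Li \cite{Li}, who enlarges a family of quadratic twists by squares of primes, in the spirit of Heath-Brown \cite{HB}. Li removes coprimality conditions by means of an Euler product, which Kubota's series does not have. We replace that step by completing the second moment to a positive quadratic form whose kernel is Zagier's $L$-function. This form satisfies an exact reciprocity for arbitrary coefficients.
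\end{itemize}

\begin{remark}
We do not prove (\ref{Conj}). For the weight $\Lambda$ our error term $X^{3/4}(\log X)^{1/2+\delta}$ exceeds the expected main term, and removing all logarithmic losses would still leave the two of the same size. We also work with smooth cutoffs throughout.
\end{remark}

\subsection{A Family of Almost Prime Weights}

We use a centered variant of the generalized von Mangoldt functions of Selberg and Bombieri \cite{Bo}.

\begin{definition}
For an integer $r\geq1$ and a square-free primary $c$, put
$$ \Lambda^{[r]}(c):=\frac12\sum_{ab=c}\mu(a)\Bigl(\log\frac{\N b}{\N a}\Bigr)^r=\frac12\,\frac{d^r}{du^r}\Big|_{u=0}\ \prod_{p\mid c}2\sinh(u\log\N p). $$
\end{definition}

\noindent The second expression shows that $\Lambda^{[r]}\geq0$, and that $\Lambda^{[r]}(c)=0$ unless the number of prime factors of $c$ is at most $r$ and has the parity of $r$. On square-free integers we have
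\begin{equation}
\Lambda^{[1]}=\Lambda,\qquad \Lambda^{[2]}=2\,\Lambda*\Lambda,\qquad \Lambda^{[3]}=\Lambda\cdot(\log\N)^2+4\,\Lambda*\Lambda*\Lambda.
\label{LowOrder}
\end{equation}

\subsection{Main Results}

Let $\F=\Q(i)$, and fix a finite set $S$ of primes containing $\lambda=1+i$. Let $\cA$ be the set of square-free primary integers coprime to $S$. For $\ell\in\Z$, let $\cX_\ell=\cX_\ell(S)$ be the finite set of characters
$$ \omega(c)=\one_{(c,S)=1}\leg{\eta}{c}_4\xi(c)^\ell, $$
where $\eta$ runs over the non-zero Gaussian integers with no prime factor outside $S$. We put
$$ \omega^*:=\ov{\omega\xi},\qquad \rho(\omega):=\Res_{s=3/4}\sum_c\frac{\gamma(c)\omega(c)}{(\N c)^{s}},\qquad \kappa:=\frac{4\zeta_\F(2)}{\pi}\prod_{p\in S}\Bigl(1+\frac1{\N p}\Bigr). $$
The residue $\rho(\omega)$ vanishes unless $\ell=0$. In that case it is a finite linear combination of Fourier coefficients of the quartic theta function. Our first result is the general formula for the bias.

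\begin{theorem}\label{Main}
Let $r\geq2$, $\omega\in\cX_\ell$, $W\in C_c^\infty((0,\infty))$ and $\delta>0$. For $X\geq 3$ we have
\begin{multline*}
\sum_c\gamma(c)\omega(c)\Lambda^{[r]}(c)W\Bigl(\frac{\N c}{X}\Bigr)=r\kappa\Bigl(\rho(\omega)+(-1)^r\ov{\rho(\omega^*)}\Bigr)\wt W\bigl(\tfrac34\bigr)X^{\frac34}(\log X)^{r-1}\\
+O\Bigl(X^{\frac34}\bigl((\log X)^{r-2}+(\log X)^{\frac12+\delta}\bigr)\Bigr),
\end{multline*}
where $\wt W$ is the Mellin transform of $W$.
\end{theorem}

It is deduced from the following mean square estimate. Write $\sigma(k)=\prod_{p\mid k}(\N p+1)$ for $k\in\cA$.

\begin{theorem}\label{TypeI}
Let $\omega\in\cX_\ell$ and $\delta>0$. For $k\in\cA$, let $U_k$ be smooth functions supported in a fixed compact subset of $(0,\infty)$, each of whose derivatives is bounded uniformly in $k$. For $Q,X\geq1$ we have
$$ \sum_{\substack{k\in\cA\\ Q/2<\N k\leq Q}}\Bigl|\sum_{k\mid c}\gamma(c)\omega(c)U_k\Bigl(\frac{\N c}{X}\Bigr)-\frac{\rho(\omega)}{\sigma(k)}\wt U_k\bigl(\tfrac34\bigr)X^{\frac34}\Bigr|^2\ll X\Bigl(1+\frac{X}{Q^2}\Bigr)^{\frac14}(\log 3Q)^{1+\delta}. $$
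\end{theorem}

We now specialize Theorem \ref{Main}, first to the setting of (\ref{Conj}). Let $\rho_\beta$ be the residue at $s=3/4$ of $\sum_{c\equiv\beta\,(4)}\gamma(c)(\N c)^{-s}$, and let $\mathsf G=L(2,\chi_{-4})$ be Catalan's constant.

\begin{corollary}\label{TwoPrimes}
Let $\beta\in\{1,1+\lambda^3\}$ and $\ell\in\Z$. Summing over ordered pairs of primary primes, we have
\begin{multline*}
\sum_{pq\equiv\beta\,(4)}\gamma(pq)\xi(pq)^{-\ell}\log\N p\,\log\N q\;W\Bigl(\frac{\N(pq)}{X}\Bigr)\\
=O\bigl(X^{\frac34}(\log X)^{\frac12+\delta}\bigr)+\pi\mathsf G\,\wt W\bigl(\tfrac34\bigr)X^{\frac34}\log X\cdot
\begin{cases}\rho_\beta&\text{if }\ell=0,\\ \ov{\rho_\beta}&\text{if }\ell=1,\\ 0&\text{otherwise.}\end{cases}
\end{multline*}
\end{corollary}

For $r=3$ the primes themselves carry one third of the total weight.

\begin{corollary}\label{ThreePrimes}
Put $C=\kappa\bigl(\rho(\omega)-\ov{\rho(\omega^*)}\bigr)\wt W(3/4)$ and
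$$ \Sigma_1=\sum_p\gamma(p)\omega(p)(\log\N p)^3W\Bigl(\frac{\N p}{X}\Bigr),\qquad \Sigma_3=\sum_c\gamma(c)\omega(c)(\Lambda*\Lambda*\Lambda)(c)W\Bigl(\frac{\N c}{X}\Bigr). $$
Then $\Sigma_1+4\Sigma_3=3CX^{3/4}(\log X)^2+O(X^{3/4}\log X)$. In particular, $\Sigma_1=(C+o(1))X^{3/4}(\log X)^2$ if and only if $\Sigma_3=(C/2+o(1))X^{3/4}(\log X)^2$.
\end{corollary}

\begin{remark}
Putting $r=1$ formally in Theorem \ref{Main} predicts $b_\beta=\frac43\pi\mathsf G\rho_\beta$ in (\ref{Conj}). The numbers $\rho_\beta$ are essentially the first Fourier coefficient of the quartic theta function, by which the other coefficients are usually normalized \cite[\S 1]{BH}. We do not evaluate them or prove that they are non-zero. We do show in Proposition \ref{NonZero} that $\rho(\omega)\neq0$ for suitable $S$ and $\omega$.
\end{remark}

\subsection{Notation and Convention}

\subsubsection{Number Theoretic Notation}

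We write $\N c=|c|^2$. An element is \emph{primary} if it is $\equiv1 \pmod{\lambda^3}$. Unless otherwise stated, sums and divisors run over primary elements, and $p,q$ are primes. The symbol $(a/b)=(a/b)_4^2$ is the quadratic one. We put
$$ [a,b]:=(-1)^{\frac{\N a-1}{4}\cdot\frac{\N b-1}{4}},\qquad g(\nu,c):=\sum_{y\bmod c}\leg{y}{c}_4e^{2\pi i\,\mathrm{Tr}(\nu y/c)}. $$
The sign $[a,b]$ is bimultiplicative, and $[a,\cdot]$ is either trivial or equal to $(-1/\cdot)_4$. The indicator functions of the two primary classes modulo $4$ are $\frac12(1\pm(-1/\cdot)_4)$.

The following facts can be found in \cite[\S 3]{DDHL}. If $(c,c')=(m,c)=1$, then
\begin{equation}
g(\nu,cc')=[c,c']\leg{c}{c'}g(\nu,c)g(\nu,c'),\qquad g(m\nu,c)=\ov{\leg{m}{c}}_4\,g(\nu,c).
\label{TwMult}
\end{equation}
For $l\geq1$, the sum $g(p^j,p^l)$ equals $(\N p)^j$ times the Gauss sum of $(\cdot/p)_4^l$ modulo $p$ if $l=j+1$. It equals $\varphi(p^l)$ if $l\leq j$ and $4\mid l$, and it vanishes otherwise. In particular $|\gamma(c)|=\mu^2(c)$, and for all primary $a,b$,
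\begin{equation}
\gamma(ab)=[a,b]\leg{a}{b}\gamma(a)\gamma(b).
\label{GammaMult}
\end{equation}
By (\ref{GammaMult}), the identity (\ref{MuGamma}) amounts to $\gamma(p)^2=-\xi(p)$.

\subsubsection{Analytic Notation}

We write $\wt U(s)=\int_0^\infty U(y)y^{s-1}dy$ and $\ang t=1+|t|$. The symbol $\int_{(u)}$ denotes the integral over the line of real part $u$, divided by $2\pi i$. For a sequence $(E_k)_{k\in\cA}$ we put
$$ \|E_k\|_Q^2:=\sum_{k\in\cA,\ \N k\leq Q}|E_k|^2,\qquad \|E_k\|_{\sim Q}^2:=\sum_{k\in\cA,\ Q/2<\N k\leq Q}|E_k|^2. $$
For $Q\geq1$ let $\theta(Q):=(10\log\log100Q)^{-1}<1/8$. Implied constants may depend on $S,\ell,r,\delta$ and on fixed test functions. They never depend on the quantities $\epsilon$ and $M$ introduced in \S\ref{DefM}.

\section{Kubota's Dirichlet Series}

\subsection{Functional Equation and Periodicity}

For $\nu\neq0$ and $\omega\in\cX_\ell$, consider the series
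$$ \psi(x;\nu,\omega):=\sum_cg(\nu,c)\omega(c)(\N c)^{-1-x},\qquad \Re x>\tfrac12. $$
With this normalization the central point is $x=0$, and $\rho(\omega)=\Res_{x=1/4}\psi(x;1,\omega)$. The next proposition contains everything that Theorems \ref{Main} and \ref{TypeI} need from the theory of metaplectic forms.

\begin{proposition}\label{Kubota}
Let $\nu$ be primary and coprime to $S$, and let $\omega\in\cX_\ell$.
\begin{itemize}
\item[(1)] The series $\psi(x;\nu,\omega)$ continues holomorphically to $\Re x\geq0$, except for a possible simple pole at $x=1/4$ when $\ell=0$. It has polynomial growth in $\Im x$ there.
\item[(2)] There are a constant $A_0\geq 0$ and an entire function $\fz$, depending only on $S$ and $\ell$, with the following properties. We have $\fz(x)\ll\ang{\Im x}^{A_0}$ for $|\Re x|\leq1$, and $1/\fz$ is a Dirichlet series converging absolutely for $\Re x>0$. On $\Re x=0$,
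$$ \fz(x)\psi(x;\nu,\omega)=(\N\nu)^{-x}\sum_{\omega'\in\cX_{-\ell}}\Phi_{\nu,\omega,\omega'}(x)\,\psi(-x;\nu,\omega'), $$
where $\Phi_{\nu,\omega,\omega'}(x)$ is holomorphic and $O(\ang{\Im x}^{A_0})$ for $-1\leq\Re x\leq1/8$, uniformly in $\nu$.
\item[(3)] For primary $m$ coprime to $S$, the residue of $\psi(x;\nu m^4,\omega)$ at $x=1/4$ is independent of $m$.
\end{itemize}
\end{proposition}
\begin{proof}
First let $S=\{\lambda\}$. By (\ref{TwMult}), a twist by $(i^a\lambda^b/\cdot)_4$ can be absorbed in the index $\nu$. Assertion (3) is then the periodicity theorem of \cite{Su,KP}; see also \cite[\S 1]{BH}. Assertions (1) and (2) are a weak form of Diaconu's functional equation \cite[\S 2, (2.48)]{Di}, recorded in \cite[\S 4, Proposition 4.3]{DDHL}. We recall its shape.

There are $24$ Dirichlet series, one for each essential cusp of the principal congruence subgroup of level $4$. Up to elementary factors, they include the two series $\sum_{c\equiv\beta\,(4)}g(\nu,c)\xi(c)^\ell(\N c)^{-1-x}$. Each of the $24$ is a linear combination of these two series at indices $i^a\lambda^b\nu$. The coefficients are polynomials in $2^{-x}$, of bounded degree and size as long as the $\lambda$-adic valuation of $\nu$ is bounded. Put
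$$ L_\ell(s)=\sum_c\xi(c)^{4\ell}(\N c)^{-s},\qquad \Gamma_\ell(x)=(2\pi)^{-3x}\prod_{j=1}^3\Gamma\Bigl(x+\frac{|\ell|}2+\frac j4\Bigr). $$
After multiplication by $\Gamma_\ell(x)L_\ell(1+4x)$, the $24$ series are holomorphic apart from possible simple poles at $x=\pm1/4$ when $\ell=0$, and are bounded for large $|\Im x|$ in vertical strips. They satisfy a functional equation under $(x,\ell)\mapsto(-x,-\ell)$. Up to a constant of modulus one, its multiplier is $(\N\nu)^{-x}$ times a fixed matrix of rational functions of $2^{-x}$, with no pole outside the lines $\Re x\in\{0,1/4\}$.

Assertion (1) follows from the Phragm\'en--Lindel\"of principle and the standard lower bound for $L_\ell(s)$ in $\Re s\geq1$. For (2), take $\fz(x)=\mathsf q(2^{-x})L_\ell(1+4x)$. Here $\mathsf q$ is a polynomial with all its roots on the unit circle, chosen to cancel the poles on $\Re x=0$ of the matrix and of $L_{\pm\ell}(1\pm4x)$. The bound for $\Phi$ follows from Stirling's formula, since $\Gamma_\ell(-x)$ is holomorphic for $\Re x<1/4$.

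Now suppose the proposition holds for $S$, and let $p\notin S$ with $p\nmid\nu$. Put $\chi=\ov{(p/\cdot)_4}$, with the convention $\chi^0(c)=\one_{p\nmid c}$. The elements of $\cX_\ell(S\cup\{p\})$ are the $\omega\chi^j$ with $\omega\in\cX_\ell(S)$ and $0\leq j\leq3$. Only moduli of $p$-adic valuation $0$ or $j+1$ contribute to $\psi(x;\nu p^j,\omega)$. Hence (\ref{TwMult}) gives
\begin{equation}
\psi(x;\nu p^j,\omega)=\psi(x;\nu,\omega\chi^j)+\alpha\,(\N p)^{-(j+1)x}\,\psi\bigl(x;\nu,\omega[p,\cdot]^{j+1}\chi^{3j+2}\bigr),
\label{AddPrime}
\end{equation}
where $\alpha=g(\nu p^j,p^{j+1})\omega(p)^{j+1}(\N p)^{-j-1}$. We have $|\alpha|<1$, and $\alpha$ depends on $\nu$ only through $(\nu/p)_4$. The map $(j,\omega)\mapsto(3j+2\bmod 4,\ \omega[p,\cdot]^{j+1})$ is an involution. So the linear system (\ref{AddPrime}) has matrix $I+\mathbf E(x)$ with $\mathbf E(x)^2$ diagonal, and its inverse $(I-\mathbf E^2)^{-1}(I-\mathbf E)$ is holomorphic and bounded in $\Re x\geq0$. This transfers (1) and (3) to $S\cup\{p\}$. It also transfers (2), once $\fz$ is multiplied by the finitely many possible diagonal entries of $I-\mathbf E^2$.
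\end{proof}

\subsection{Moduli Divisible by a Given Integer}

For $k\in\cA$ define
$$ D_k(x,\omega):=\sum_b\frac{\gamma(kb)\omega(b)}{(\N b)^{\frac12+x}},\qquad \Psi_k(x,\omega):=\gamma(k)\psi(x;k^2,\omega[k,\cdot]),\qquad \Delta_k(x):=\prod_{p\mid k}\Bigl(1-\frac{\omega(p)^4}{(\N p)^{1+4x}}\Bigr). $$

\begin{lemma}\label{DPsi}
We have
\begin{equation}
\Psi_k=\sum_{jn=k}\frac{\omega(j)^3}{(\N j)^{\frac12+3x}}\Delta_nD_n,\qquad \Delta_kD_k=\sum_{jn=k}\frac{\mu(j)\omega(j)^3}{(\N j)^{\frac12+3x}}\Psi_n.
\label{DPsiEq}
\end{equation}
In particular $D_k$ has the properties in Proposition \ref{Kubota} (1).
\end{lemma}
\begin{proof}
We have $g(k^2,c)=0$ unless $c=d^3b$ with $k=de$ and $(b,k)=1$. Reducing the variable of summation modulo $d$ gives $g(k^2,d^3)=(\N d)^{5/2}[d,d](e/d)\ov{\gamma(d)}$. Also $g(k^2,b)=(k/b)(\N b)^{1/2}\gamma(b)$. By (\ref{TwMult}),
$$ g(k^2,c)=(\N d)^{\frac52}(\N b)^{\frac12}[d,d][d,b]\leg ed\leg eb\ov{\gamma(d)}\gamma(b). $$
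Since $[k,c]=[d,d][e,d][d,b][e,b]$, two applications of (\ref{GammaMult}) give $\gamma(k)[k,c]g(k^2,c)=(\N d)^{5/2}(\N b)^{1/2}\gamma(eb)$. Therefore
$$ \Psi_k=\sum_{de=k}\frac{\omega(d)^3}{(\N d)^{\frac12+3x}}\sum_{(b,d)=1}\frac{\gamma(eb)\omega(b)}{(\N b)^{\frac12+x}}=\sum_{de=k}\frac{\omega(d)^3}{(\N d)^{\frac12+3x}}\sum_{h\mid d}\frac{\mu(h)\omega(h)}{(\N h)^{\frac12+x}}D_{eh}. $$
Putting $d=hj$ and $n=eh$ yields the first formula. The second is its M\"obius inverse.
\end{proof}

The following is a form of Suzuki's evaluation \cite{Su} of the theta coefficients at squares. We derive it from periodicity, in our normalization.

\begin{lemma}\label{Residue}
We have
$$ \Res_{x=1/4}\ \omega(k)(\N k)^{-\frac12-x}D_k(x,\omega)=\frac{\rho(\omega)}{\sigma(k)}. $$
In particular $\Res_{x=1/4}D_k\ll(\N k)^{-1/4}$.
\end{lemma}
\begin{proof}
We may assume $\ell=0$. For a function $f(c)$ depending only on $(c,k)$, let $\mathsf R(f)$ be the residue at $x=1/4$ of $\sum_c\gamma(c)\omega(c)f(c)(\N c)^{-1/2-x}$. By Lemma \ref{DPsi} the pole is at most simple. We must show $\mathsf R(\one_{k\mid c})=\mathsf R(1)/\sigma(k)$.

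Let $m\mid k$. Only moduli of valuation $0$, $4$ or $5$ at each $p\mid m$ contribute to $\psi(x;m^4,\omega)$, and we find
$$ \psi(x;m^4,\omega)=\sum_c\frac{\gamma(c)\omega(c)}{(\N c)^{\frac12+x}}\prod_{p\mid m}w_p(c),\qquad w_p(c)=\begin{cases}1+(1-\frac1{\N p})(\N p)^{-4x}&\text{if }p\nmid c,\\ (\N p)^{-4x}&\text{if }p\mid c.\end{cases} $$
At $x=1/4$ we have $w_p-1=-(1-(\N p)^{-2})f_p$, where $f_p(c)=\one_{p\mid c}-(\N p+1)^{-1}$. By Proposition \ref{Kubota} (3) and inclusion-exclusion, $\mathsf R(\prod_{p\mid n}f_p)=0$ for every divisor $n\neq1$ of $k$. It remains to expand $\one_{k\mid c}=\prod_{p\mid k}(f_p+(\N p+1)^{-1})$.
\end{proof}

\section{Reduction to Short Sums}

\subsection{The Extremal Constant}\label{DefM}

Fix $\ell$ and put $\Omega=\cX_\ell\cup\cX_{-\ell}$. Choose $A_0$ valid for both $\pm\ell$, and put $A=6A_0+1$. Fix $V\in C_c^\infty((1/2,2))$ with $\sum_{n\in\Z}V(y/2^n)=1$ for all $y>0$. For $U\in C_c^\infty((0,\infty))$ put
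$$ T_k(B,\tau,\omega;U):=\sum_b\frac{\gamma(kb)\omega(b)}{(\N b)^{\frac12+i\tau}}U\Bigl(\frac{\N b}{B}\Bigr). $$
Let $0<\delta\leq1$ and $0<\epsilon\leq1/10$, and put $w(Q):=Q^{1+\epsilon}(\log3Q)^{1+\delta}$.

\begin{definition}
Let $M=M(\epsilon)$ be the least number $\geq1$ such that
$$ \|T_k(B,\tau,\omega;V)\|_Q^2\leq Mw(Q)\ang\tau^A $$
for all $Q\geq1$, $0<B\leq Q$, $\tau\in\R$ and $\omega\in\Omega$.
\end{definition}

The quadratic large sieve over $\Q(i)$ \cite{On,GL} states that
$$ \sum_{\N k\leq Q}\mu^2(k)\Bigl|\sum_{\N b\leq B}\mu^2(b)a_b\leg kb\Bigr|^2\ll_\epsilon(QB)^{\epsilon/2}(Q+B)\sum_b|a_b|^2. $$
Together with (\ref{GammaMult}), it shows that $M$ is finite. This is our only use of it. The goal is to bound $M$ independently of $\epsilon$.

We record three elementary inequalities. First, for fixed $U$ and all $B>0$, $Q\geq1$,
\begin{equation}
\|T_k(B,\tau,\omega;U)\|_Q^2\ll Mw(Q+B)\ang\tau^A.
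\label{AnyU}
\end{equation}
Indeed, write $U(y)$ as a finite sum of the products $U(y)V(y/2^n)$ and apply Mellin inversion to $U$ on the imaginary axis. Then enlarge $Q$ to $\max(Q,2^nB)$ and use Minkowski's inequality.

Second, let $0<\theta\leq\theta(Q)$ and $\N k\leq Q$. Separating the primes according to whether $\N p\leq e^{1/\theta}$, we get $\sum_{p\mid k}(\N p)^{-1+4\theta}\ll\log(1/\theta)$. Hence
\begin{equation}
\prod_{p\mid k}\bigl(1-(\N p)^{-1+4\theta}\bigr)^{-1}\ll\theta^{-O(1)},\qquad \Delta_k(x)^{\pm1}\ll\theta^{-O(1)}\quad(\Re x\geq-\theta).
\label{Euler}
\end{equation}

Third, for the same $\theta$ and any numbers $E^{(j)}_n$,
\begin{equation}
\Bigl\|\sum_{jn=k}(\N j)^{-\frac12}E^{(j)}_n\Bigr\|_Q^2\ll\theta^{-O(1)}\max_{\N j\leq Q}\ \N j\cdot\|E^{(j)}_n\|^2_{Q/\N j}.
\label{Divisor}
\end{equation}
To see this, bound the square of the inner sum by $\sum_{j\mid k}(\N j)^{-1+\theta}\cdot\sum_{jn=k}(\N j)^{-\theta}|E_n^{(j)}|^2$. Then use (\ref{Euler}) and $\sum_j(\N j)^{-1-\theta}\ll\theta^{-1}$.

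\subsection{Estimation of Short Integrals}

Below, a \emph{multiplier} on a closed vertical strip is a holomorphic function of rapid decay in that strip. It will be important that multipliers may depend arbitrarily on $k$.

\begin{lemma}\label{Short}
Let $Q\geq1$, $0<Y\leq Q$, $0<\theta\leq\theta(Q)$, $\tau\in\R$ and $\omega\in\Omega$. Let $H_k$ be multipliers on $-\theta\leq\Re x\leq1$ with $|H_k(x)|\leq\ang{\Im x-\tau}^{-A-2}$. Then
$$ \Bigl\|\int_{(0)}H_k(x)D_k(x,\omega)Y^xdx\Bigr\|_Q^2\ll\theta^{-O(1)}Mw(Q)\ang\tau^A, $$
and the same bound holds with $\Psi_k$ in place of $D_k$.
\end{lemma}
\begin{proof}
Move the contour to $\Re x=1$. By Lemma \ref{Residue} the residue is $O((Y/\N k)^{1/4})$, and its squared norm is $O(Q)$. On the new line, expand $D_k$ and insert the partition $\sum_BV(\N b/B)=1$, where $B=1,2,4,\dots$. Each piece is a Dirichlet polynomial. Move its contour to $\Re x=u$, with $u=-\theta$ if $B\leq Y$ and $u=1$ otherwise. By Minkowski's inequality and (\ref{AnyU}) with $U(y)=y^{-u}V(y)$, the norm of this piece is
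$$ \ll(Y/B)^u\bigl(Mw(Q+B)\ang\tau^A\bigr)^{\frac12}. $$
Since $w(Q+B)\ll w(Q)(1+B/Q)^{5/4}$, summing over $B$ proves the first assertion.

For $\Psi_k$, insert the first formula of (\ref{DPsiEq}). For each $j$, apply the first assertion with $Q/\N j$, $Y/(\N j)^3$ and $H_{jn}\Delta_n$ in place of $Q$, $Y$ and $H_k$, using (\ref{Euler}). We conclude by (\ref{Divisor}), because $\N j\cdot w(Q/\N j)\leq w(Q)$.
\end{proof}

\subsection{Estimation of Long Integrals}

The functional equation converts long sums into short ones, but it applies to $\fz\Psi_k$ rather than to $\Psi_k$. We insert the factor $\fz$ with a mollifier. In this way no contour crosses a pole of $1/\fz$.

\begin{lemma}\label{Long}
Let $Q\geq1$, $B>0$, $\tau\in\R$ and $\omega\in\Omega$. Let $H_k$ be multipliers on $|\Re x|\leq1$ with $|H_k(x)|\leq\ang{\Im x-\tau}^{-A-A_0-2}$. Then
$$ \Bigl\|\int_{(0)}H_k(x)D_k(x,\omega)B^xdx\Bigr\|_{\sim Q}^2\ll\theta(Q)^{-O(1)}\Bigl(1+\frac BQ\Bigr)^{\frac14}Mw(Q)\ang\tau^{A+2A_0}. $$
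\end{lemma}
\begin{proof}
Put $\theta=\theta(Q)$ and insert the second formula of (\ref{DPsiEq}). Fix $j$, write $k=jn$, and put
$$ Q'=Q/\N j,\qquad Y=\min\bigl(Q',B/(\N j)^3\bigr),\qquad RY=B/(\N j)^3. $$
Then $1\leq R\leq1+B/Q$. By (\ref{Divisor}), it suffices to prove
\begin{equation}
\Bigl\|\int_{(0)}H_k(x)\Delta_k(x)^{-1}\Psi_n(x,\omega)(RY)^xdx\Bigr\|^2_{\sim Q'}\ll\theta^{-O(1)}R^{\frac14}Mw(Q')\ang\tau^{A+2A_0},
\label{LongGoal}
\end{equation}
where the norm is taken over $n$ coprime to $j$.

Write $(\fz\Delta_k)^{-1}=\sum_{m\geq1}\alpha_k(m)m^{-x}$, the sum being over positive integers. We have $\sum_m|\alpha_k(m)|m^{-1/8}\ll1$ uniformly in $k$. Put $\fm_k(x)=\sum_{m<R}\alpha_k(m)m^{-x}$. Then
\begin{equation}
\fm_k(x)R^x\ll R^{\frac18}\quad(\Re x\leq\tfrac18),\qquad \bigl(\Delta_k^{-1}-\fz\fm_k\bigr)(x)R^x\ll|\fz(x)|R^{\frac18}\quad(\Re x\geq\tfrac18).
\label{Moll}
\end{equation}
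Split the integral in (\ref{LongGoal}) according to $\Delta_k^{-1}=(\Delta_k^{-1}-\fz\fm_k)+\fz\fm_k$.

By (\ref{Moll}) and (\ref{Euler}), throughout $-\theta\leq\Re x\leq1$ we have
$$ H_k(x)\bigl(\Delta_k^{-1}-\fz\fm_k\bigr)(x)R^x\ll\theta^{-O(1)}R^{\frac18}\ang\tau^{A_0}\ang{\Im x-\tau}^{-A-2}. $$
So Lemma \ref{Short} bounds the first part as required.

The second part vanishes if $R=1$. Otherwise $Y=Q'$. Apply Proposition \ref{Kubota} (2) with $\nu=n^2$, and change $x$ to $-x$. We obtain a sum over $\omega'\in\Omega$ of integrals
$$ \int_{(0)}\Bigl\{H_k(-x)\,\fm_k(-x)R^{-x}\,\Phi(-x)\Bigl(\frac{\N n}{Q'}\Bigr)^{2x}\Bigr\}\Psi_n(x,\omega')(Q')^xdx, $$
where $\Phi$ is zero or one of the functions in that proposition. Recall that $Q'/2<\N n\leq Q'$. By (\ref{Moll}), the expression in braces is a multiplier on $-\theta\leq\Re x\leq1$ of size $O(R^{1/8}\ang\tau^{A_0}\ang{\Im x-\tau}^{-A-2})$. A second application of Lemma \ref{Short} proves (\ref{LongGoal}).
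\end{proof}

\begin{corollary}\label{Maximal}
For fixed $U$ and all $Q\geq1$, $B>0$, $\tau\in\R$, $\omega\in\Omega$, we have
$$ \Bigl\|\max_{B\leq B'\leq2B}|T_k(B',\tau,\omega;U)|\Bigr\|^2_{\sim Q}\ll\theta(Q)^{-O(1)}\Bigl(1+\frac BQ\Bigr)^{\frac14}Mw(Q)\ang\tau^{A+2A_0}+(BQ)^{\frac12}. $$
\end{corollary}
\begin{proof}
Let $B_k$ realize the maximum. Up to a factor of modulus one, $T_k(B_k,\tau,\omega;U)$ equals $\int_{(1)}H_k(x)D_k(x,\omega)B^xdx$ with $H_k(x)=\wt U(x-i\tau)(B_k/B)^x$. Move the contour to $\Re x=0$, and apply Lemmas \ref{Residue} and \ref{Long}.
\end{proof}

\section{A Reciprocity for Quadratic Twists}

\subsection{A Positive Form with Zagier's Kernel}

In this section a sum over $k$ without further condition runs over the non-zero ideals of $\Z[i]$. Each is represented by its generator of the form $\lambda^ak'$ with $k'$ primary. Let $F$ be a finitely supported function on $\cA$, whose support lies in a single class modulo $4$. For $d\in\cA$ and $Y>0$ put
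$$ C_{d,k}(F):=\sum_bF(db)\leg kb,\qquad \cQ(F;Y):=\sum_{d\in\cA}\sum_k\N d\cdot e^{-\N(kd^2)/Y}\,|C_{d,k}(F)|^2. $$
The terms with $d=1$ form the usual second moment. The other terms are non-negative, and they make the following duality exact.

\begin{proposition}\label{Duality}
Let $B>0$ and $K=B^2/Y$. Put $F_z(b)=F(b)(\N b/B)^{z-1/2}$ and
$$ \cR(z):=\sum_{d\in\cA}\sum_k\N d\cdot\phi_3\Bigl(\frac{\N(kd^2)}{K}\Bigr)|C_{d,k}(F_z)|^2,\qquad \phi_a(y):=\min(y^{-\frac14},y^{-a}). $$
Then
$$ \cQ(F;Y)\ll Y\sum_b|F(b)|^2+\frac YB\sum_{u\in\{1/4,3\}}\int_\R e^{-|t|}\cR(u+it)\,dt. $$
\end{proposition}
\begin{proof}
Opening the square, we get
$$ \cQ(F;Y)=\sum_{b_1,b_2}F(b_1)\ov{F(b_2)}\int_{(3)}\Gamma(z)Z_{b_1,b_2}(z)Y^zdz, $$
$$ Z_{b_1,b_2}(z):=\sum_{d\mid(b_1,b_2)}(\N d)^{1-2z}\sum_k\leg{k}{b_1b_2/d^2}(\N k)^{-z}. $$
Write $b_1b_2=mh^2$ with $h=(b_1,b_2)$. Then $m$ is square-free and coprime to $h$. Since $b_1\equiv b_2\pmod 4$ we have $(i/m)=1$. So $\chi_m=(\cdot/m)$ is a real primitive Hecke character of conductor $m$, and
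\begin{equation}
Z_{b_1,b_2}(z)=L(z,\chi_m)\prod_{p\mid h}\bigl(1-\chi_m(p)(\N p)^{-z}+(\N p)^{1-2z}\bigr).
\label{Zagier}
\end{equation}
This is the $L$-function of Siegel and Zagier \cite{Za} attached to the discriminant $mh^2$, in the number field form given by Luo--Pi--Wu \cite[\S 1.2]{LPW}. The factor at $p$ in (\ref{Zagier}) equals $(\N p)^{1-2z}$ times its value at $1-z$, and $\chi_m$ has root number $1$. Hence
$$ \Gamma(z)Z_{b_1,b_2}(z)=\pi^{2z-1}\N(b_1b_2)^{\frac12-z}\,\Gamma(1-z)Z_{b_1,b_2}(1-z). $$

Move the contour to $\Re z=-2$. Poles occur only when $b_1=b_2=b$. The residue at $z=1$ is $\pi Y/4$. The residue at $z=0$ is $-\N b/4$, which is negative and may be dropped. In the remaining integral apply the functional equation and change $z$ to $1-z$. After expanding $Z_{b_1,b_2}$ again, it becomes
$$ \frac YB\sum_{d\in\cA}\sum_k\N d\int_{(3)}\pi^{1-2z}\Gamma(z)\Bigl(\frac{K}{\N(kd^2)}\Bigr)^zC_{d,k}(F_z)\,\ov{C_{d,k}(F_{\bar z})}\,dz. $$
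In the terms with $\N(kd^2)\leq K$, move the contour to $\Re z=1/4$. The result follows from $\Gamma(u+it)\ll e^{-|t|}$ and the inequality between arithmetic and geometric means.
\end{proof}

\subsection{Estimation of the Dual Side}

We now fix $\omega\in\Omega$, $\tau\in\R$ and a primary class $\beta$ modulo $4$, and take
\begin{equation}
F(b)=\one_{b\equiv\beta\,(4)}\frac{\gamma(b)\omega(b)}{(\N b)^{\frac12+i\tau}}V\Bigl(\frac{\N b}{B}\Bigr).
\label{ChoiceF}
\end{equation}

\begin{lemma}\label{DualSide}
Let $Q\geq1$ and $0<K\leq B\leq Q$, and put $L=\log\log100Q$. For $u\in\{1/4,3\}$ we have
$$ \cR(u+it)\ll L^{O(1)}\Bigl(K\Bigl(\frac BK\Bigr)^{\frac14}\frac{w(Q)}{Q}M\ang{\tau-t}^{A+2A_0}+(BK)^{\frac12}\log3Q\Bigr). $$
\end{lemma}
\begin{proof}
Put $z=u+it$ and $U(y)=y^{u-1/2}V(y)$, and abbreviate
$$ \mathcal T_m(B'):=\sum_{\omega'\in\Omega}|T_m(B',\tau-t,\omega';U)|^2. $$

We first express $C_{d,k}(F_z)$ through the sums $T_m$. Write $k=k_Sk_1k_2^2$, where $k_S$ is composed of primes in $S$, $k_1\in\cA$, and $k_2$ is coprime to $S$. Put
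$$ f=(k_1,d),\qquad d=fd_0,\qquad k_1=fk_0,\qquad n=k_0d_0\in\cA. $$
By (\ref{GammaMult}),
$$ \gamma(db)\leg kb=\gamma(d)\ov{\gamma(n)}\cdot[dn,b]\leg{k_S}{b}\cdot\gamma(nb)\,\one_{(b,fk_2)=1}. $$
For $b$ coprime to $S$, the function $[dn,b](k_S/b)\one_{db\equiv\beta\,(4)}$ is a combination of two characters in $\cX_0$ with coefficients $\pm1/2$. Detect $(b,fk_2)=1$ by M\"obius inversion, with a square-free variable $e\mid fk_2$. Only $e$ coprime to $n$ contribute. Cauchy's inequality gives
$$ \N d\cdot|C_{d,k}(F_z)|^2\ll\Bigl(\sum_{e\mid fk_2}\frac{\mu^2(e)}{\N e}\Bigr)\sum_{\substack{e\mid fk_2\\ ne\in\cA}}\mathcal T_{ne}\Bigl(\frac{B}{\N(de)}\Bigr). $$
The first factor is $\ll\log\log(100\,\N k)\ll L\,(1+\N(kd^2)/K)$. So it can be replaced by $L$ if $\phi_3$ is replaced by $\phi_2$.

Next we collect the terms with the same index $m=ne$. Write $e=e_1e_2$ with $e_1=(e,f)$. Then $k_2=e_2k_3$ for some $k_3$, and $h:=d_0e_2$ divides $m$. We have
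$$ \N(de)=\N(hfe_1),\qquad \N(kd^2)=\N(k_Sk_3^2)\,\frac{\N(mhf^3)}{\N e_1}\geq\N(k_Sk_3^2)\,\N(mhf^2). $$
The triple $(d,k,e)$ is determined by $(k_S,k_3,f,e_1,m,d_0,e_2)$. The function $\phi_2$ is decreasing, and
$$ \sum_{k_S}\sum_{k_3}\phi_2\bigl(\N(k_Sk_3^2)\,y\bigr)\ll\phi(y):=\min(y^{-\frac12},y^{-2}). $$
With $\mathrm d(h)$ the number of divisors of $h$, it follows that
\begin{equation}
\cR(z)\ll L\sum_{f}\sum_{e_1\mid f}\sum_{m\in\cA}\sum_{h\mid m}\mathrm d(h)\,\phi\Bigl(\frac{\N(mhf^2)}{K}\Bigr)\mathcal T_m\Bigl(\frac{B}{\N(hfe_1)}\Bigr).
\label{Regrouped}
\end{equation}

Finally, fix $f$ and $e_1$, and consider the block $Q_1/2<\N m\leq Q_1$, $J/2<\N h\leq J$, where $Q_1,J\in\{1,2,4,\dots\}$. Put
$$ y=\frac{Q_1J(\N f)^2}{K},\qquad B_1=\frac{B}{J\,\N(fe_1)},\qquad \theta=\theta\bigl((1+y)Q\bigr). $$
Since $Q_1\leq yQ$, we have $\theta\leq\theta(Q_1)$. By (\ref{Euler}), for each $m$ in the block,
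$$ \sum_{h\mid m,\ \N h\leq J}\mathrm d(h)\leq J^{1-\theta}\prod_{p\mid m}\bigl(1+2(\N p)^{-1+\theta}\bigr)\ll\theta^{-O(1)}J^{1-\theta}. $$
The argument of $\mathcal T_m$ lies in $[B_1,2B_1]$, so Corollary \ref{Maximal} applies to the sum over $m$. Its parameters satisfy
$$ 1+\frac{B_1}{Q_1}\leq\frac BK\,\N f\,\Bigl(1+\frac1y\Bigr),\qquad w(Q_1)\ll\frac{Ky}{J(\N f)^2}\cdot\frac{w(Q)}{Q}(1+y)^{\frac14},\qquad B_1Q_1\leq\frac{BKy}{J^2(\N f)^3}. $$
Hence the block contributes at most a constant times
$$ \theta^{-O(1)}J^{-\theta}\phi(y)\Bigl(\frac{y^{\frac34}(1+y)^{\frac12}}{(\N f)^{\frac74}}\,K\Bigl(\frac BK\Bigr)^{\frac14}\frac{w(Q)}{Q}M\ang{\tau-t}^{A+2A_0}+\frac{y^{\frac12}}{(\N f)^{\frac32}}(BK)^{\frac12}\Bigr). $$
We index the blocks by $(y,J)$. For fixed $y$ we have $\sum_JJ^{-\theta}\ll\theta^{-1}$, and $\theta^{-O(1)}\ll L^{O(1)}(1+y)^{1/4}$. The variable $y$ runs over a geometric progression of ratio $2$ with $y\geq1/Q$. The sum over $y$ is therefore $O(1)$ in the first term and $O(\log3Q)$ in the second. The sums over $f$ and $e_1$ in (\ref{Regrouped}) converge.
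\end{proof}

\subsection{Global Estimation}

\begin{proposition}\label{Bounded}
We have $M(\epsilon)\ll1$ uniformly in $0<\epsilon\leq1/10$.
\end{proposition}
\begin{proof}
Let $Q\geq1$ and $0<B\leq Q$. By (\ref{GammaMult}), $|T_k(B,\tau,\omega;V)|$ is at most the sum of $|C_{1,k}(F)|$ over the two classes $\beta$, with $F$ as in (\ref{ChoiceF}). Let $P_0$ be a large constant, and put
$$ P=P_0\ang\tau^{6A_0}\log3Q,\qquad Y=QP^2,\qquad K=B^2/Y\leq B. $$
For $k\in\cA$ and a prime $p$ with $P<\N p\leq2P$, separating the multiples of $p$ gives
$$ C_{1,k}(F)=C_{1,kp^2}(F)+\leg kp C_{p,k}(F). $$
Since $k$ is square-free, the index pairs $(1,kp^2)$ and $(p,k)$ are all distinct as $k$ and $p$ vary. If $\N k\leq Q$, each of them occurs in $\cQ(F;Y)$ with weight at least $e^{-4}$. Averaging over $p$, as in \cite{Li}, we obtain
$$ \|C_{1,k}(F)\|_Q^2\ll\frac{\log P}{P}\cQ(F;Y). $$
Now apply Proposition \ref{Duality} and Lemma \ref{DualSide}. We have $\sum_b|F(b)|^2\ll1$ and
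$$ \frac YB\,K\Bigl(\frac BK\Bigr)^{\frac14}=B^{\frac34}Y^{\frac14}\leq QP^{\frac12},\qquad \frac YB(BK)^{\frac12}=(BY)^{\frac12}\leq QP. $$
Consequently
$$ \|T_k(B,\tau,\omega;V)\|_Q^2\ll QP\log P+L^{O(1)}Q\log(3Q)\log P+L^{O(1)}\frac{\log P}{P^{1/2}}\ang\tau^{2A_0}\cdot Mw(Q)\ang\tau^A. $$
As $A=6A_0+1$ and $\delta>0$, the first two terms are $O_{P_0}(w(Q)\ang\tau^A)$. As $P^{-1/2}\log P\ll P^{-1/3}$, the last one is $O(P_0^{-1/3}Mw(Q)\ang\tau^A)$. Choosing $P_0$ large, independently of $\epsilon$, we get $M\leq M/2+O(1)$. Since $M$ is finite, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TypeI}]
By Proposition \ref{Bounded} we may let $\epsilon\to0^+$ in Lemma \ref{Long}. That lemma then holds with $\theta(Q)^{-O(1)}Mw(Q)$ replaced by $Q(\log3Q)^{1+2\delta}$, for every $\delta>0$. Put $B=X/Q$. By Mellin inversion,
$$ \sum_{k\mid c}\gamma(c)\omega(c)U_k\Bigl(\frac{\N c}{X}\Bigr)=B^{\frac12}\int_{(1)}H_k(x)D_k(x,\omega)B^xdx,\qquad H_k(x)=\omega(k)\wt U_k\bigl(\tfrac12+x\bigr)\Bigl(\frac{Q}{\N k}\Bigr)^{\frac12+x}. $$
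Move the contour to $\Re x=0$. By Lemma \ref{Residue} the residue is $\rho(\omega)\sigma(k)^{-1}\wt U_k(3/4)X^{3/4}$. Lemma \ref{Long} with $\tau=0$ bounds the remaining integral, and the theorem follows on renaming $\delta$.
\end{proof}

\section{Computation of the Bias}

\subsection{The General Formula}

\begin{proof}[Proof of Theorem \ref{Main}]
We may assume that $W$ is real and $X$ is large. Choose a real smooth function $\eta$ on $\R$ with $\eta(v)+\eta(-v)=1$ and $\eta(v)=0$ for $v\leq-1$. Put $G(v)=v^r\eta(v)$, so that $v^r=G(v)+(-1)^rG(-v)$. For square-free $c=ab$ we have $\mu(b)=\mu(c)\mu(a)$. Exchanging $a$ and $b$ in the terms with $G(-v)$ therefore gives
$$ 2\Lambda^{[r]}(c)=\bigl(1+(-1)^r\mu(c)\bigr)\sum_{a\mid c}\mu(a)\,G\Bigl(\log\frac{\N c}{(\N a)^2}\Bigr). $$
By (\ref{MuGamma}) we have $\mu\gamma\omega=\ov{\gamma\omega^*}$. So the sum in the theorem equals
\begin{equation}
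\frac12\Bigl(I(\omega)+(-1)^r\,\ov{I(\omega^*)}\Bigr),\qquad I(\omega):=\sum_{a\in\cA}\mu(a)\sum_{a\mid c}\gamma(c)\omega(c)U_a\Bigl(\frac{\N c}{X}\Bigr),
\label{Split}
\end{equation}
where $U_a(y)=W(y)G(\log(Xy)-2\log\N a)$.

The function $U_a$ vanishes unless $\N a\ll X^{1/2}$. For $Q/2<\N a\leq Q$, each of its derivatives is $O(\log^r(2+X/Q^2))$. By Cauchy's inequality and Theorem \ref{TypeI}, replacing the inner sums of this dyadic block by their main terms costs
$$ \ll X^{\frac34}(\log X)^{\frac12+\delta}\Bigl(\frac{X}{Q^2}\Bigr)^{-\frac18}\log^r\Bigl(2+\frac{X}{Q^2}\Bigr). $$
Summing over the dyadic $Q\ll X^{1/2}$, we obtain
\begin{equation}
I(\omega)=\rho(\omega)X^{\frac34}\int_0^\infty W(y)\,\mathcal G(\log(Xy))\,y^{-\frac14}dy+O\bigl(X^{\frac34}(\log X)^{\frac12+\delta}\bigr),
\label{IMain}
\end{equation}
where $\mathcal G(v):=\sum_{a\in\cA}\mu(a)\sigma(a)^{-1}G(v-2\log\N a)$.

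It remains to evaluate $\mathcal G$. Let $\zeta^S_\F$ be the Dedekind zeta function without its Euler factors at $S$. Then
$$ f(s):=\sum_{a\in\cA}\frac{\mu(a)}{\sigma(a)(\N a)^s}=\prod_{p\notin S}\Bigl(1-\frac{(\N p)^{-s}}{\N p+1}\Bigr)=\frac{f_1(s)}{\zeta_\F^S(1+s)}, $$
where $f_1$ is an Euler product converging absolutely for $\Re s>-1/2$, and $f_1(0)=\zeta_\F^S(2)$. Since $\zeta_\F$ has residue $\pi/4$ at $1$, we get $f(0)=0$ and $f'(0)=\kappa$. By the classical zero-free region, the function $\mathsf m(u)=\sum_{a\in\cA,\,\N a\leq e^u}\mu(a)/\sigma(a)$ decays faster than any power of $u$. From $f(s)=s\int_0^\infty\mathsf m(u)e^{-su}du$ we get $\int_0^\infty\mathsf m(u)du=\kappa$.

For $v\geq2$ and $u\geq0$ we have $G'(v-2u)=rv^{r-1}+O(v^{r-2}(1+u)^{r-1})$. Partial summation gives
$$ \mathcal G(v)=2\int_0^\infty\mathsf m(u)G'(v-2u)\,du=2r\kappa v^{r-1}+O(v^{r-2}). $$
Inserting this in (\ref{IMain}), for $\omega$ and for $\omega^*$, and then in (\ref{Split}) completes the proof.
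\end{proof}

\begin{proposition}\label{NonZero}
There are $S$ and $\omega\in\cX_0(S)$ with $\rho(\omega)\neq0$. For such $\omega$ the main term in Theorem \ref{Main} is non-zero for every $r\geq2$, provided $\wt W(3/4)\neq0$.
\end{proposition}
\begin{proof}
The quartic theta function is not reduced to its constant term. Its other Fourier coefficients are finite linear combinations of residues at $x=1/4$ of the series $\psi(x;\nu,\omega_0)$, with $\nu$ primary and $\omega_0\in\cX_0(\{\lambda\})$ (see \cite[\S 4]{DDHL}, and \cite{FDH} for their mean square). So one such residue is non-zero. By Proposition \ref{Kubota} (3) we may take $\nu$ free of fourth powers. Let $S$ consist of $\lambda$ and the primes dividing $\nu$. Applying (\ref{AddPrime}) at each odd prime of $S$ writes $\psi(x;\nu,\omega_0)$ as a combination of the series $\psi(x;1,\omega)$, $\omega\in\cX_0(S)$, with entire coefficients. Hence some $\rho(\omega)$ is non-zero. For this $\omega$ we have $\omega^*\in\cX_{-1}$, so $\rho(\omega^*)=0$.
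\end{proof}

\subsection{The Cases $r=2$ and $r=3$}

\begin{proof}[Proof of Corollary \ref{TwoPrimes}]
Take $S=\{\lambda\}$. Then $\kappa=6\zeta_\F(2)/\pi=\pi\mathsf G$. The function $\one_{c\equiv\beta\,(4)}\xi(c)^{-\ell}$ is a real linear combination of the two characters $\omega=\omega_0\xi^{-\ell}$ with $\omega_0\in\{1,(-1/\cdot)_4\}$. For these we have $\omega^*=\omega_0\xi^{\ell-1}$. So the terms $\rho(\omega)$ add up to $\rho_\beta\one_{\ell=0}$, and the terms $\ov{\rho(\omega^*)}$ add up to $\ov{\rho_\beta}\one_{\ell=1}$. Now apply Theorem \ref{Main} with $r=2$, and use (\ref{LowOrder}) and the vanishing of $\gamma$ outside the square-free integers.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ThreePrimes}]
By (\ref{LowOrder}), this is Theorem \ref{Main} with $r=3$.
\end{proof}

\end{document}
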